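# Volumes of small balls control the scalar curvature of continuous metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Gromov's smoothing conjecture for volumic scalar curvature on closed manifolds of every dimension. If the small balls of a continuous Riemannian metric are as small as scalar curvature $\ge\kappa$ predicts, then the metric is a uniform limit of smooth metrics with scalar curvature $\ge\kappa$. The same estimate proves the generalized (macroscopic) Geroch conjecture, with the sharp constant and with rigidity, for all radii and all metrics in a fixed $C^0$ neighbourhood of the flat metrics.

## 1. Introduction

Let $g$ be a continuous Riemannian metric on a closed $n$-manifold $M$, $n\ge2$. With $\omega_n$ the volume of the Euclidean unit ball, put
$$S_r(g,x)=\frac{6(n+2)}{r^2}\Big(1-\frac{\operatorname{Vol}_gB_g(x,r)}{\omega_nr^n}\Big).$$
For smooth $g$, this converges to the scalar curvature $R_g(x)$ as $r\to0$. Gromov [G3, §26] proposed to define lower scalar curvature bounds by comparing balls of uniformly small radius with balls in a model space; see also Deng [D]. His condition $\mathrm{Sc}^{\mathrm{vol}}(g)\ge\kappa$ gives
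$$\liminf_{r\to0}\ \inf_{x\in M}S_r(g,x)\ge\kappa.\tag{1.1}$$
Two conjectures, which we paraphrase, say that ball volumes carry the global content of scalar curvature.

* **Smoothing conjecture** [G3, §26]. A continuous metric with $\mathrm{Sc}^{\mathrm{vol}}\ge\kappa>0$ is a uniform limit of smooth metrics of positive scalar curvature.
* **Generalized Geroch conjecture** [G1, Gu1]. For every metric on $T^n$ and every $r>0$, some $r$-ball in the universal cover has volume at least $\omega_nr^n$.

### Previous results

Gromov [G2] and Bamler [B] showed that $R\ge\kappa$ passes to $C^2$ uniform limits of $C^2$ metrics. Burkhardt-Guim [BG] characterized all uniform limits of such metrics by Ricci flow. For $C^0\cap W^{1,n}$ metrics, $n\ge3$, being such a limit is equivalent to the distributional bound; see Lee–Litzinger–Simon [LLS].

Wang and Wang [WW] proved that the distributional bound implies the volume bound for $C^1$ metrics, and that this can fail for Hölder metrics. The smoothing conjecture concerns the opposite implication. To my knowledge it was not known whether a continuous metric on $T^3$ can satisfy (1.1) with $\kappa>0$.

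Chodosh and Vikman [CV] recently proved the generalized Geroch conjecture for $n=2$, using uniformization. In higher dimensions it is known with a non-sharp constant (Guth [Gu2]). For a fixed smooth metric it is known for sufficiently small radii (Schoen–Yau [SY], Gromov–Lawson [GL]) and for sufficiently large radii (Burago–Ivanov [BI]).

### New results

**Theorem A.** *Let $g$ be a continuous metric on a closed manifold and let $\kappa\in\mathbb R$. The following are equivalent.*

1. *There are continuous metrics $g_i\to g$ uniformly and radii $r_i\to0$ such that $\liminf_i\inf_xS_{r_i}(g_i,x)\ge\kappa$.*
2. *The metric $g$ is a uniform limit of smooth metrics with $R\ge\kappa$.*

Only one radius is tested for each $g_i$, and no relation between $r_i$ and $\|g_i-g\|_{C^0}$ is assumed. Taking $g_i=g$ gives the smoothing conjecture.

**Corollary B.** *A continuous metric on a closed manifold $M$ that satisfies (1.1) is a uniform limit of smooth metrics with $R\ge\kappa$. If $\kappa>0$, then $M$ carries a smooth metric of positive scalar curvature. If $\kappa=0$ and $M=T^n$, then $(M,g)$ is isometric, as a metric space, to a flat torus.*

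The last sentence follows from the first by [BG, Theorem 1.7 and Corollary 1.9].

**Theorem C.** *For each $n$ there is $\varepsilon_n>0$ with the following property. Let $g_0$ be any flat metric on $T^n$, and let $g$ be a smooth non-flat metric with $|g-g_0|_{g_0}\le\varepsilon_n$. Then for every $r>0$ the universal cover of $(T^n,g)$ contains an $r$-ball of volume greater than $\omega_nr^n$.*

No derivative of $g$ is controlled, and $\varepsilon_n$ depends neither on $r$ nor on $g_0$.

We do not prove the generalized Geroch conjecture for metrics far from flat. We also use the uniformity in $x$ in (1.1), so the purely pointwise test of [WW] is not treated.

### Strategy

Ball volume has no usable second-order expansion in the $C^0$ topology, because geodesics are unstable. We only need a lower bound, and in §2 the eikonal equation supplies one. In divergence-free coordinates its quadratic term is positive at all frequencies.

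Section 3 constructs bi-Lipschitz coordinates that are almost divergence-free, using geometric rigidity. Sections 4 and 5 show that the volume bound at scale $r$ implies a scalar curvature bound for the Ricci flow at a larger scale, with one loss term and one gain term. The loss lives at a single scale, whereas the gain is a sum over scales. In §6 we choose a scale at which the gain absorbs the loss.

### Notation and quoted results

Constants $c,C>0$ depend only on $n$ unless stated otherwise. The Euclidean metric is $\delta$, the ball of radius $s$ about $0$ is $B_s$, and $\|\cdot\|$ is the $L^2$ norm. Put $N=n+8$ and
$$w_\ell(y)=\ell^{-n}(1+|y|/\ell)^{-N},\qquad \tilde w_\ell(y)=\ell^{-n}(1+|y|/\ell)^{-2N},\qquad \|u\|_{w_\ell}^2=\int|u|^2w_\ell .$$
We write $w=w_1$. The linearizations of $R$ and $2\operatorname{Ric}$ at $\delta$ are
$$Lh=\operatorname{div}\operatorname{div}h-\Delta\operatorname{tr}h,\qquad Ph=-\Delta h+\mathcal L_{\mathsf Bh}\delta,\qquad\text{where } \mathsf Bh=\operatorname{div}h-\tfrac12\nabla\operatorname{tr}h.$$
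Both annihilate Lie derivatives $\mathcal L_X\delta$. We use the following facts.

**(R) Geometric rigidity** [FJM, CDM]. For $1<p<\infty$, a ball $B$ and $F\in W^{1,p}(B,\mathbb R^n)$, there is $Q\in SO(n)$ with $\int_B|dF-Q|^p\le C_p\int_B\operatorname{dist}^p(dF,SO(n))$.

**(CZ)** The operators $\partial_i\partial_j\int_0^{\ell^2}e^{t\Delta}dt$ are bounded on $L^p$ for $1<p<\infty$, and their kernels have Gaussian decay outside $B_\ell$. Hence they are bounded, uniformly in $\ell$, on $L^p$ weighted by any translate of $w_\ell$ or $\tilde w_\ell$.

**(F1)** [SSS, KL] If $h\in C_c^\infty(\mathbb R^n)$ and $\eta=\sup|h|$ is small, the Ricci–DeTurck flow
$$\partial_th=g^{ab}\partial_a\partial_bh+g^{-1}*g^{-1}*\partial h*\partial h,\qquad g=\delta+h,\tag{1.2}$$
has a smooth solution with bounded derivatives for all $t\ge0$. It satisfies $|\partial^kh(t)|\le C_k\eta t^{-k/2}$. The same holds for smooth periodic data.

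**(F2)** [S] Let $\hat g$ be a smooth metric on a closed manifold. Ricci–DeTurck flows with background $\hat g$, started from smooth metrics sufficiently $C^0$-close to $\hat g$, exist for a uniform time and stay close to $\hat g$. They satisfy $|\hat\nabla^kg|\le C_kt^{-k/2}$, where $C_k$ depends only on $n$ and on bounds for finitely many derivatives of the curvature of $\hat g$.

**(F3)** Complete Ricci flows of bounded curvature are unique forwards [CZh] and backwards [K] in time.

## 2. A lower bound for the volume of unit balls

Let $g=\delta+h$ on $\mathbb R^n$. For $\theta\in S=S^{n-1}$ write
$$U=\tfrac12\operatorname{tr}h,\qquad p=\tfrac12h(\theta,\theta),\qquad [u](x)=\int_0^1u(x+r\theta)\,dr .$$
The first variation of $V(x)=\operatorname{Vol}_gB_g(x,1)$ is
$$\mathcal Vh(x)=\int_S\Big(\int_0^1U(x+r\theta)r^{n-1}dr-[p](x)\Big)d\theta=-\frac{\omega_n}{6(n+2)}\,(W*Lh)(x).\tag{2.1}$$
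Here $W$ is the probability density on $B_1$ proportional to $\int_{|y|}^1(s^{2-n}-s)\,ds$. The second equality is proved in [WW, Lemma 2.2].

Define $\|u\|_*^2=\int\min(1,|\xi|^2)|\hat u|^2d\xi$, using the unitary Fourier transform. Then
$$\|u\|_*^2\asymp\int_{B_1}\|u(\cdot+v)-u\|^2dv,\qquad\|u(\cdot+v)-u\|\le C(1+|v|)\|u\|_*.\tag{2.2}$$

**Proposition 2.1.** *Let $0<\lambda\le\lambda_0(n)$, and let $h\in C_c^\infty$ satisfy $|h|\le\lambda^2$. Let $\chi>0$ satisfy $|\nabla\chi|\le\lambda\chi$ and $|\nabla^2\chi|\le\lambda^2\chi$. Suppose that*
$$\|\chi h\|\le\beta,\qquad\operatorname{div}h=\operatorname{div}k+q,\qquad\|\chi k\|+\|\chi q\|\le\lambda\beta$$
*for a matrix field $k$ and a vector field $q$. Then*
$$\int\chi^2\big(W*Lh-S_1(g,\cdot)\big)\,dx\ge c\|\chi h\|_*^2-C\lambda^2\beta^2 .$$

*Proof.* By (2.1) it suffices to bound $\int\chi^2(V-\omega_n-\mathcal Vh)$ from below. Put $H=\chi h$. Call a quantity *negligible* if it is $O(\lambda\beta\|H\|_*+\lambda^2\beta^2)$.

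Let $\pi$ be the orthogonal projection onto $\xi^\perp$, and define $\hat H^0=\pi\hat H\pi$. Then $\operatorname{div}H^0=0$ and $|\hat H-\hat H^0|\le2|\hat H\xi|/|\xi|$. Since $\operatorname{div}H=\operatorname{div}(\chi k)+\chi q+(h-k)\nabla\chi$, we get
$$\|H-H^0\|_*\le C\lambda\beta.\tag{2.3}$$

**Step 1: segments and their defect.** Fix $x$. Write $v=r\theta$ and $u(v)=d_g(x,x+v)$. Along the ray $x+r\theta$, put
$$f=|\theta|_g,\qquad J=\sqrt{\det g},\qquad D=f-\partial_ru .$$
Then $0\le D\le3$, and $\int_0^rD\le C\lambda^2$ for $r\le 2$. The eikonal equation $|du|_g=1$ gives, almost everywhere,
$$D=\tfrac f2\,\big|du-g\theta/f\big|_g^2.\tag{2.4}$$

Define $r_0=r_0(x,\theta)$ by $\int_0^{r_0}f=1$, and let $r_1\ge r_0$ be the first radius at which $u=1$. Both are $1+O(\lambda^2)$, and $\int_{r_0}^{r_1}f=\int_0^{r_1}D$. Let $V_0(x)=\int_S\int_0^{r_0}Jr^{n-1}dr\,d\theta$. This is the volume of the star-shaped region that [CV] use in dimension two.

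Fix a small $a=a(n)>0$, to be chosen in Step 4, and take $\lambda_0$ small in terms of $a$. Then
$$\int\chi^2(V-V_0)\ge(1-C\lambda^2)\mathcal D,\qquad\mathcal D:=\int\chi^2(x)\int_S\int_0^{1-a}D\,dr\,d\theta\,dx.\tag{2.5}$$

**Step 2: expansion of $V_0$.** Since $\int_1^{r_0}f=1-[f]$, we have $r_0-1=-[p]+O(\lambda^2[|h|])$ and
$$\int_0^{r_0}Jr^{n-1}=\int_0^1Jr^{n-1}+1-[f]+\int_1^{r_0}J(r^{n-1}-1)+\int_1^{r_0}(J-f).$$
Up to cubic terms, $J=1+U+\frac12U^2-\frac14|h|^2$ and $f=1+p-\frac12p^2$. The next-to-last integral is $\frac{n-1}2[p]^2+O(\lambda^2[|h|^2])$.

The last integral cannot be expanded pointwise, since derivatives of $h$ are not controlled. However, the condition that a segment has $g$-length less than $1$ is symmetric in its endpoints. Fubini's theorem therefore gives
$$\int\chi^2(x)\int_1^{r_0(x,\theta)}(J-f)(x+r\theta)\,dr\,dx=\int(J-f)(y)\int_1^{r_0(y,-\theta)}\chi^2(y-r\theta)\,dr\,dy .$$
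The right side equals $-\int\chi^2(x)[p](x)(U-p)(x+\theta)\,dx+O(\lambda^2\beta^2)$. Hence
$$\int\chi^2(V_0-\omega_n-\mathcal Vh)=\int\chi^2Q(h)+O(\lambda^2\beta^2),$$
where
$$Q(h)(x)=\int_S\Big(\int_0^1\big(\tfrac12U^2-\tfrac14|h|^2\big)r^{n-1}dr+\tfrac12[p^2]+\tfrac{n-1}2[p]^2-[p]\,(U-p)(x+\theta)\Big)d\theta .$$

This is a superposition of terms $\mathsf b_\theta(h(x+s\theta),h(x+s'\theta))$, with $s,s'\in[0,1]$ and bilinear forms $\mathsf b_\theta=\mathsf b_{-\theta}$. Moreover
$$\frac{\chi(x)^2}{\chi(x+s\theta)\chi(x+s'\theta)}=1-(s+s')\,\theta\cdot\nabla\log\chi(x)+O(\lambda^2).$$
In the term containing $\nabla\log\chi$, we may replace both translates of $H$ by $H(x)$ at negligible cost, by (2.2). What remains is odd in $\theta$. So $\int\chi^2Q(h)-\int Q(H)$ is negligible.

Put $\tau=\xi\cdot\theta$ and
$$E(\tau)=\int_0^1e^{is\tau}ds,\qquad A=1-|E(\tau)|^2,\qquad B=1-\frac{\sin\tau}\tau .$$
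For a constant tensor $h$, the means of $p$ and $p^2$ over $S$ are $U/n$ and $(U^2+\frac12|h|^2)/(n(n+2))$. It follows that $Q$ vanishes on constants. We apply Plancherel's theorem and subtract the zero value of the symbol at $\xi=0$:
$$\int Q(H)=\iint\Big(-\tfrac{n-1}2A|p|^2+B\big(\operatorname{Re}U\bar p-|p|^2\big)\Big)d\theta\,d\xi,\tag{2.6}$$
where $U$ and $p$ are now formed from $\hat H(\xi)$. Since $A,B\le C\min(1,|\xi|^2)$, (2.3) allows us to replace $H$ by $H^0$ at negligible cost.

**Step 3: the defect.** Choose a cutoff $0\le\zeta(r)\le1$, supported in $(a,1-a)$ and equal to $1$ on $[2a,1-2a]$. Let $\langle\cdot,\cdot\rangle_\zeta$ and $\|\cdot\|_\zeta$ refer to the measure $\zeta\,dr\,d\theta\,dx$. Gradients are taken in $v$, and $\perp$ denotes the component orthogonal to $\theta$. Put $\alpha=\chi(x)(\nabla u-h(x+v)\theta)^\perp$. By (2.4),
$$2\mathcal D\ge(1-C\lambda^2)\|\alpha\|_\zeta^2-C\lambda^2\beta^2.\tag{2.7}$$

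Set
$$\phi=\tfrac12\int_0^rH(x+s\theta)(\theta,\theta)\,ds,\qquad\psi=\chi(x)(u-r)-\phi,\qquad\alpha_1=(\nabla\phi-H(x+v)\theta)^\perp .$$
Then
$$\alpha=\alpha_1+(\nabla\psi)^\perp+O(\lambda|H(x+v)|),\qquad\partial_r\psi=-\chi(x)D+O(\lambda|H(x+v)|).$$
Since $(\int_0^rD)^2\le C\lambda^2\int_0^rD$, the $L^2$ norm of $\psi$ over $\{r\le1-a\}$ is at most $C\lambda(\sqrt{\mathcal D}+\beta)$.

We test $\alpha$ against $Z=Z[H^0]$, where for any tensor field $T$
$$Z[T](x,v)=\Big(\int_0^1T(x+sv)\,ds-T(x+v)\Big)\theta .$$
For $T=H^0$, the matrix in parentheses is divergence-free in $v$, and its $L^2(dx)$ norm is at most $C\|H\|_*$. Integration by parts in $v$ gives
$$|\langle\nabla\psi,Z\rangle_\zeta|\le C_a\lambda(\sqrt{\mathcal D}+\beta)\|H\|_* .$$
Next, $|Z[H]|\le C\lambda^2\chi(x)$ pointwise, and $\|Z-Z[H]\|_\zeta\le C\lambda\beta$ by (2.3). Using $D^2\le3D$, we get
$$|\langle\partial_r\psi,Z\cdot\theta\rangle_\zeta|\le C\lambda^2\mathcal D+C\lambda\beta\big(\sqrt{\mathcal D}+\|H\|_*\big).$$
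For small $\lambda_0$, these two estimates imply
$$|\langle(\nabla\psi)^\perp,Z\rangle_\zeta|\le a\mathcal D+a\|H\|_*^2+C_a\lambda^2\beta^2.\tag{2.8}$$

Take Fourier transforms in $x$. Since $e^{is}-E(s)=sE'(s)$,
$$\hat Z=-r\tau E'(r\tau)\hat H^0\theta,\qquad\hat\alpha_1=rE'(r\tau)\Big(\tfrac12\hat H(\theta,\theta)\xi-\tau\hat H\theta\Big)^\perp .$$
Because $\hat H^0\xi=0$, we have $(\xi-\tau\theta)\cdot\hat H^0\theta=-\tau\hat H^0(\theta,\theta)$. Therefore
$$\hat\alpha_1\cdot\overline{\hat Z}=|r\tau E'(r\tau)|^2\Big((\hat H\theta)^\perp\cdot\overline{\hat H^0\theta}+\tfrac12\hat H(\theta,\theta)\overline{\hat H^0(\theta,\theta)}\Big).$$
By (2.3), $2\langle\alpha_1,Z\rangle_\zeta-\|Z^\perp\|_\zeta^2$ equals $\|Z\|_\zeta^2$ up to a negligible error. Also $\frac d{dr}\big(r|E(r\tau)|^2\big)=1-|r\tau E'(r\tau)|^2$, so $\int_0^1|r\tau E'(r\tau)|^2dr=A$. Removing $\zeta$ changes $\|Z\|_\zeta^2$ by at most $Ca\|H\|_*^2$.

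Combining these facts with $\|\alpha\|_\zeta^2\ge2\langle\alpha,Z\rangle_\zeta-\|Z^\perp\|_\zeta^2$, (2.7) and (2.8), we obtain
$$\mathcal D\ge\tfrac12\iint A\,|\hat H^0\theta|^2d\theta\,d\xi-Ca\|H\|_*^2-C_a\lambda^2\beta^2.\tag{2.9}$$

**Step 4: positivity.** Put $m=n-1$ and $z=|\pi\theta|^2\le1$, and form $U,p$ from $\hat H^0$. Average over the orthogonal maps fixing $\xi$. The means of $|\hat H^0\theta|^2$, $p$ and $|p|^2$ are
$$\frac{z|\hat H^0|^2}m,\qquad\frac{zU}m,\qquad z^2\,\frac{|U|^2+\frac12|\hat H^0|^2}{m(m+2)} .$$
The sum of the integrands in (2.6) and (2.9) therefore averages to
$$\frac{z|\hat H^0|^2}{2m}\Big(A-z\,\frac{mA+2B}{2(m+2)}\Big)+\frac{z|U|^2}m\Big(B-z\,\frac{mA+2B}{2(m+2)}\Big).\tag{2.10}$$

Let $s=\sin(\tau/2)/(\tau/2)$. Then $2B-A=1-2s\cos(\tau/2)+s^2\ge0$. Also $2A-B\ge0$, since it is twice the variance of the cosine on $[-\tau/2,\tau/2]$. So the second term of (2.10) is nonnegative, and the first is at least $zA|\hat H^0|^2/(4(m+2))$.

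Finally, $\int_SzA\,d\theta\ge c\min(1,|\xi|^2)$. With (2.3) and (2.5), this gives
$$\int\chi^2(V-\omega_n-\mathcal Vh)\ge(c-Ca)\|H\|_*^2-C_a\lambda^2\beta^2 .$$
Choose $a$ with $Ca\le c/2$. ∎

To pass from $W*Lh$ to the heat evolution of $Lh$, we need to deconvolve by $W$.

**Lemma 2.2.** *Let $\sigma\in(0,1)$ and $\Lambda\ge\Lambda_0(n,\sigma)$, and let $G$ be the Euclidean heat kernel at time $\Lambda^2$. There is a smooth radial $\chi>0$ with*
$$W*\chi^2=G+\sigma\,W*\tilde w_\Lambda*G,\qquad c_\sigma\tilde w_\Lambda\le\chi^2\le C\tilde w_\Lambda,\qquad|\nabla^k\chi|\le C_\sigma\Lambda^{-k}\chi\quad(k=1,2).$$

*Proof.* Let $\mathsf W(\xi)=\int e^{-i\xi\cdot y}W\,dy$. Applying (2.1) to $h=e^{i\xi\cdot y}\delta$ gives, with positive constants $c,c'$,
$$|\xi|^2\mathsf W(\xi)=c\int_S\int_0^1(1-nr^{n-1})\cos(r\xi\cdot\theta)\,dr\,d\theta=c'\int_{B_1}\Big(\frac{\sin\xi\cdot v}{\xi\cdot v}-\cos\xi\cdot v\Big)dv .$$
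A chord parallel to $\xi$ of half-length $l$ contributes $2|\xi|^{-1}(\operatorname{Si}-\sin)(l|\xi|)$, where $\operatorname{Si}$ is the sine integral.

The function $\operatorname{Si}s-\sin s$ is asymptotic to $s^3/9$ at $0$ and increases on $[0,\pi]$. For $s\ge\pi$ it is at least $\pi/2-1/s-1>1/5$. Hence $\mathsf W\ge c(1+|\xi|)^{-3}$. All derivatives of $\mathsf W$ are bounded, and $\mathsf W(0)=1$.

It follows that $e^{-|\xi|^2}/\mathsf W(\xi/\Lambda)\to e^{-|\xi|^2}$ in the Schwartz topology as $\Lambda\to\infty$. So $G=W*G^\sharp$, where $|\nabla^k(G^\sharp-G)|\le o(1)\Lambda^{-k}\tilde w_\Lambda$ for $k\le2$. Take $\chi^2=G^\sharp+\sigma\,\tilde w_\Lambda*G$. ∎

## 3. Good charts

For a map $F$ from an oriented Riemannian domain to $\mathbb R^n$, let $s_g(F)=\operatorname{dist}(dF\,g^{-1/2},SO(n))$. This is the strain of non-Euclidean elasticity [LP], and it does not depend on the oriented coordinates used. The next lemma is a small-strain version of the Lipschitz truncation used in [FJM].

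**Lemma 3.1.** *Let $F:\mathbb R^n\to\mathbb R^n$ be smooth and equal to the identity outside a compact set. Put $e=s_\delta(F)$, and let $0<\mu\le\mu_0(n)$. Suppose that the mean of $e^2$ is at most $\mu^2$ on every ball $B(y,s)$ with $s\ge(1+|y|)/10$. Then for every $\iota>0$ there is a diffeomorphism $\tilde F$, equal to the identity outside a compact set, such that*
$$s_\delta(\tilde F)\le C\mu,\qquad\|d\tilde F-dF\|_w^2\le C\int_{\{e>\mu/2\}}e^2w+\iota .$$

*Proof.* Let $\Omega$ be the union of the open balls $B$ on which the mean of $e^2$ exceeds $\mu^2$. This set is bounded. For each such ball, $w$ is comparable to a constant on $5B$, and $\mu^2|B|\le\frac43\int_{B\cap\{e>\mu/2\}}e^2$. The Vitali lemma gives
$$\mu^2\int_\Omega w\le C\int_{\{e>\mu/2\}}e^2w .$$

Let $\varrho(y)=\min\{\operatorname{dist}(y,\Omega^c),1+|y|\}$. Cover $\Omega$, with bounded overlap, by balls $B^i=B(y_i,\varrho_i/10)$, where $\varrho_i=\varrho(y_i)$. Take a subordinate partition of unity with $|\nabla\phi_i|\le C/\varrho_i$.

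The ball $20B^i$ either meets $\Omega^c$ or is covered by the hypothesis, so the mean of $e^2$ on it is at most $\mu^2$. By (R) and the Poincaré inequality, there is a rigid motion $A_i$ such that $|dF-dA_i|^2+\varrho_i^{-2}|F-A_i|^2$ has mean at most $C\mu^2$ on $20B^i$. If $B^i$ meets $B^j$, it follows that $|dA_i-dA_j|+\varrho_i^{-1}|A_i-A_j|\le C\mu$ on $B^i$.

The series $F'=F+\sum\phi_i(A_i-F)$ converges in $W^{1,2}_{\rm loc}$, and $\|dF'-dF\|_w^2\le C\mu^2\int_\Omega w$. On $\Omega$ we have $F'=\sum\phi_iA_i$, so $s_\delta(F')\le C\mu$ there. Off $\Omega$ we have $dF'=dF$ almost everywhere and $e\le\mu$.

Let $\tilde F$ be a radial mollification of $F'$ at a small scale. Applying (R) at that scale gives $s_\delta(\tilde F)\le C\mu$ everywhere. So $\tilde F$ is a proper local diffeomorphism of $\mathbb R^n$, hence a diffeomorphism. ∎

**Lemma 3.2.** *Let $g-\delta\in C_c^\infty$ with $|g-\delta|\le\varepsilon\le\varepsilon_0(n)$. Let $\beta>0$ and $\varrho=(\varepsilon/\beta)^{1/4}$. Suppose that $\int_{B_{2\varrho}}s_g(F)^2w\le\beta^2$ for some smooth map $F$. Then there is an orientation-preserving diffeomorphism $\Phi$ of $\mathbb R^n$, fixing $0$, such that $h=\Phi_*g-\delta\in C_c^\infty$ satisfies*
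$$|h|\le C\sqrt\varepsilon,\quad\|h\|_w\le C\beta,\quad\operatorname{div}h=\operatorname{div}k+q,\quad\|k\|_w\le C\sqrt\varepsilon\,\beta,\quad\|q\|_w\le C\beta .$$

*Proof.* Each diffeomorphism below is 2-bi-Lipschitz. We translate it so that it fixes $0$; it then changes $w$ by a bounded factor.

**Step 1: small $L^2$ norm.** We first find a chart in which $g=\delta+h_1$, with $|h_1|\le C\varepsilon$ and $\|h_1\|_w\le C\beta$. If $\beta\ge\varepsilon$, the identity works.

Otherwise $\varrho>1$. For $1\le s\le2\varrho$, the mean of $s_\delta(F)^2$ on $B_s$ is at most $C(s^8\beta^2+\varepsilon^2)\le C\varepsilon^2$. By (R), after composing $F$ with a rigid motion, $|dF-I|^2+\varrho^{-2}|F-\mathrm{id}|^2$ has mean at most $C\varepsilon^2$ on $B_{2\varrho}$.

Use a cutoff on $B_{2\varrho}\setminus B_\varrho$ to join $F$ to the identity, and call the result $F_1$. Then $\|s_g(F_1)\|_w^2\le\beta^2+C\varepsilon^2\varrho^{-8}\le C\beta^2$. The mean of $s_\delta(F_1)^2$ is at most $C\varepsilon^2$ on every $B_s$ with $s\ge1$.

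Apply Lemma 3.1 with $\mu$ a large multiple of $\varepsilon$. Where $s_\delta(F_1)>\mu/2$, we have $s_\delta(F_1)\le Cs_g(F_1)$. The resulting diffeomorphism is therefore the required chart.

**Step 2: the gauge.** Let $\mathsf a=1-e^{-|\xi|^2}$, and define $\hat h^0=\mathsf a^2\pi\hat h_1\pi$ and $\hat h^2=(1-\mathsf a^2)\hat h_1$. We have
$$\hat h_1-\pi\hat h_1\pi=\xi\otimes Y+Y\otimes\xi,\qquad Y=|\xi|^{-2}\hat h_1\xi-\tfrac12|\xi|^{-4}\hat h_1(\xi,\xi)\,\xi .$$
So $h_1=h^0+h^2+\mathcal L_X\delta$, where $\hat X=-i\mathsf a^2Y$. Note that $\operatorname{div}h^0=0$ and $\|\nabla h^2\|_w\le C\beta$.

Since $\mathsf a/|\xi|^2$ is the symbol of $\int_0^1e^{t\Delta}dt$, the field $X$ is Schwartz, and (CZ) applies to $h_1\mapsto h^0$ and to $h_1\mapsto\nabla X$. Hence
$$\int\big(|h_1|^4+|h^0|^4+|\nabla X|^4\big)w\le C\varepsilon^2\beta^2,$$
and $|\nabla X|^2$ has mean at most $C\varepsilon^2$ on every ball of radius at least $1/10$.

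Cut off $X$ far away, which causes an arbitrarily small error. Apply Lemma 3.1 to $\mathrm{id}+X$ with $\mu=\sqrt\varepsilon$. We get a diffeomorphism $\Phi_2$ with $s_\delta(\Phi_2)\le C\sqrt\varepsilon$, and $\mathsf E=d\Phi_2-I$ satisfies
$$\|\mathsf E-\nabla X\|_w^2\le C\mu^{-2}\int|\nabla X|^4w+\iota\le C\varepsilon\beta^2 .$$
As $\mathsf E$ is bounded, $|\mathsf E|^2\le C|\mathsf E-\nabla X|+C|\nabla X|^2$. Thus $\||\mathsf E|^2\|_w\le C\sqrt\varepsilon\beta$.

Put $h=\Phi_{2*}(\delta+h_1)-\delta$. Then $|h|\le C\sqrt\varepsilon$ and
$$h\circ\Phi_2=h_1-\mathsf E-\mathsf E^T+O(|\mathsf E|^2+|h_1|^2).$$
So $\|h\|_w\le C\beta$ and $\|h\circ\Phi_2-h^0-h^2\|_w\le C\sqrt\varepsilon\beta$.

The Piola transform $\tilde h^0=(h^0d\Phi_2^T/\det d\Phi_2)\circ\Phi_2^{-1}$ has divergence-free rows, and $|\tilde h^0\circ\Phi_2-h^0|\le C|h^0||\mathsf E|$. Take $k=h-\tilde h^0-h^2\circ\Phi_2^{-1}$ and $q=\operatorname{div}(h^2\circ\Phi_2^{-1})$. ∎

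## 4. Ricci flow in a good chart

**Definition.** A smooth Ricci flow $g(t)$, $0\le t\le1$, on a closed manifold $M$ is *$\varepsilon$-tame* if every $x\in M$ has a smooth family of embeddings $\Psi_t:B_{10}\to M$ such that:

* $\Psi_0(0)=x$, and the components of $\Psi_t^{-1}$ solve the heat equation of $g(t)$;
* $|\partial^k(\Psi_t^*g(t)-\delta)|\le\varepsilon t^{-k/2}$ for $0\le k\le4$.

Then $\Psi_t^*g(t)-\delta$ solves (1.2), and a fixed point of $M$ drifts by at most $C\varepsilon\sqrt t$ in these coordinates. Tameness is preserved by $g(t)\mapsto T^{-1}g(Tt)$ for $T\le1$.

Until the end of §6 the flow is $\varepsilon$-tame, with $\varepsilon$ small. On $M$, the distance $d$ and the balls $B(x,s)$ refer to $g(0)$, and $\mu_t$ is the volume measure of $g(t)$. The charts give $|\nabla^k\mathrm{Rm}|\le C\varepsilon t^{-1-k/2}$ for $k\le2$, and
$$\mu_t(B(x,s))\asymp s^n\quad(\sqrt t\le s\le2),\qquad d_{g(t)}\le2d+\sqrt t\quad(d\le1).\tag{4.1}$$

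For $0<\ell\le\varepsilon$, we measure how far $g(0)$ is from flat near $x$ at scale $\ell$ by
$$b(x,\ell)^2=\ell^4+\inf_{F\in C^\infty(M,\mathbb R^n)}\int_{B(x,1)}s_{g(0)}(F)^2\,w_\ell(d(x,y))\,d\mu_0(y).$$
Either orientation of the ball may be used. The function $b(\cdot,\ell)$ is upper semicontinuous, and $\ell^2\le b\le C\varepsilon$.

Fix $x$, and identify $B_9$ with its image under $\Psi_0$. Extend $g(0)$ from $B_9$ to a metric $g^x$ on $\mathbb R^n$ by cutting off $\Psi_0^*g(0)-\delta$.

If $d(x,y)\le1$, we can apply Lemma 3.2 to $g^x$, centred at $y$ and rescaled by $\ell$, with $\beta=Cb(y,\ell)$. Indeed, $\beta\ge\ell^2$ ensures that the ball used there has radius at most $2\sqrt\ell<1/2$. We call the result a *good chart at $(y,\ell)$*. It sends $y$ to $0$, and with $b=b(y,\ell)$ its metric $\delta+h$ satisfies
$$|h|\le C\sqrt\varepsilon,\quad\|h\|_{w_\ell}\le Cb,\quad\operatorname{div}h=\operatorname{div}k+q,\quad\|k\|_{w_\ell}\le C\sqrt\varepsilon\,b,\quad\|q\|_{w_\ell}\le Cb/\ell.\tag{4.2}$$

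Conversely, let $\Phi$ be a good chart at $(x,\ell)$. For $d(x,z)\le1$, $\ell'\le\varepsilon$ and any smooth $F$, the definition of $b$ gives
$$b(z,\ell')^2\le\ell'^4+C\int s_{\delta+h}(F)^2\,w_{\ell'}(\cdot-\Phi(z)).\tag{4.3}$$
Taking $F=\mathrm{id}$ shows that
$$b(z,\ell)\le Cb(x,\ell)\quad\text{if }d(x,z)\le\ell.\tag{4.4}$$

**Lemma 4.1.** *Let $\Phi$ be a good chart at $(x,\ell)$, with metric $\delta+h$, and put $\beta=b(x,\ell)$. There are embeddings $\Xi_t:B_3\to M$, $0\le t\le\ell^2$, whose images contain $B(x,2)$, such that*
$$\Xi_0=\Phi^{-1},\qquad|\Xi_t^*g(t)-\delta|\le C\sqrt\varepsilon,\qquad d(\Xi_t,\Xi_0)\le C\sqrt{\varepsilon t}.$$
*For $0<\vartheta\le1$ and $\vartheta\ell^2\le t\le\ell^2$ they satisfy*
$$\big|R(\Xi_ty,t)-Le^{t\Delta}h(y)\big|+\Big|2|\operatorname{Ric}|(\Xi_ty,t)-|Pe^{t\Delta}h(y)|\Big|\le C_\vartheta\,\ell^{-2}\beta^2(1+|y|/\ell)^N .$$

*Proof.* **Locality.** Let $v$ be the difference on $B_9$ between $\Psi_t^*g(t)$ and the solution of (1.2) starting from $g^x$. It is smooth, vanishes at $t=0$, and satisfies
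$$\partial_tv=g^{ab}\partial_a\partial_bv+O\big(\varepsilon t^{-1/2}|\partial v|+\varepsilon t^{-1}|v|\big).$$
For a cutoff $\zeta$ it follows that
$$\frac d{dt}\int\zeta^2|v|^2\le\frac1{2t}\int\zeta^2|v|^2+C\int|\nabla\zeta|^2|v|^2 .$$
Integrating with the factor $t^{-1/2}$ gains one power of $t$ each time the cutoff is shrunk. So $\|v\|_{L^2(B_8)}\le C_jt^j$ for every $j$. Interpolation with the $C^3$ bounds gives $\|v\|_{C^2(B_7)}\le Ct^2$. The curvatures of the two metrics thus differ by at most $Ct\le C\ell^{-2}\beta^2$.

By (F3), the solutions of (1.2) starting from $g^x$ and from $\Phi_*g^x$ are isometric at each time. The isometry differs from $\Phi$ by the two DeTurck drifts, hence by at most $C\sqrt{\varepsilon t}$. Composing its inverse with $\Psi_t$ defines $\Xi_t$. It remains to estimate the curvature of the solution $h(t)$ starting from $h$.

**Linearization.** Rescale to $\ell=1$. Since $|\nabla w|\le Cw$, the energy estimate for (1.2) gives
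$$\sup_{t\le1}\|h(t)\|_w^2+\int_0^1\|\partial h(t)\|_w^2dt\le C\beta^2 .$$
For $t\ge\vartheta/4$, regard (1.2) as a homogeneous linear system whose coefficients are controlled by (F1). Interior estimates give $|\partial^kh(t)|^2\le C_{k,\vartheta}\beta^2/w$ for $t\ge\vartheta/2$.

Write (1.2) as $\partial_th=\Delta h+\partial Q_1+Q_0$, where $|Q_1|\le C|h||\partial h|$ and $|Q_0|\le C|\partial h|^2$. Then
$$h(t)-e^{t\Delta}h=\int_0^te^{(t-s)\Delta}(\partial Q_1+Q_0)\,ds .$$
For $s\le t/2$, put all derivatives on the heat kernel. Its derivatives at $y-z$ are bounded by $C_\vartheta w(z)/w(y)$, and $\int_0^1\!\int(|Q_0|+|Q_1|)w\le C\beta^2$. For $s\ge t/2$, put the derivatives on $Q_0,Q_1$ and use the interior estimates.

Thus $|\partial^2(h(t)-e^{t\Delta}h)|\le C_\vartheta\beta^2/w$. The curvature differs from its linearization by $O(|h||\partial^2h|+|\partial h|^2)$, which obeys the same bound. ∎

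## 5. Two local inequalities

The first inequality converts the volume hypothesis into a scalar curvature bound. It is essential that its constants do not depend on $\Lambda$.

**Lemma 5.1.** *For $\sigma\in(0,1)$ there are $c,C,\Lambda_0>0$, depending only on $n$ and $\sigma$, with the following property. Let $\Lambda\ge\Lambda_0$, $\varepsilon\le\varepsilon(n,\sigma,\Lambda)$ and $\ell=\Lambda r\le\varepsilon$. Suppose that $S_r(g(0),\cdot)\ge\kappa$, where $|\kappa|\le r^{-2}$. Put $u=R(\cdot,\ell^2)-\kappa$. Then for every $x$,*
$$u(x)+\sigma\int_{B(x,1)}u_+\,w_\ell(d(x,\cdot))\,d\mu_{\ell^2}\ \ge\ c\,\Gamma(x)-C\ell^{-2}b(x,\ell)^2,$$
*where*
$$\Gamma(x)=\ell^{-n}\int_{B(x,\ell)}r^{-2}b(\cdot,r)^2d\mu_0+\ell^{-n}\int_{r^2}^{\ell^2}\!\int_{B(x,\ell)}|\operatorname{Ric}|^2d\mu_t\,dt .$$

*Proof.* Take a good chart at $(x,\ell)$, and put $\beta=b(x,\ell)$. Divide all lengths by $r$, keeping the numbers $b$ unchanged. Then $|\kappa|\le1$, and the permitted error is $C\Lambda^{-2}\beta^2$. Let $y_0$ be the position of $x$ at time $\Lambda^2$ in the coordinates of Lemma 4.1. Then $|y_0|\le\Lambda$.

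Let $\chi$ be the function of Lemma 2.2, centred at $y_0$, with parameter $\sigma'$ a small dimensional multiple of $\sigma$. By (4.2), Proposition 2.1 applies with $\lambda=C/\Lambda$ once $\varepsilon$ is small. Put $u_{\rm lin}=Le^{\Lambda^2\Delta}h-\kappa$. Then
$$\begin{aligned}u_{\rm lin}(y_0)+\sigma'(W*\tilde w_\Lambda*u_{\rm lin})(y_0)&=\int\chi^2(W*Lh-\kappa)\\&\ge\int\chi^2(S_1-\kappa)+c\|\chi h\|_*^2-C\Lambda^{-2}\beta^2 .\end{aligned}$$

On $B_{1/(2r)}$ we have $S_1\ge\kappa$. Outside this ball, $S_1$ and $u_{\rm lin}$ are bounded, and the mass of the weights is at most $C\ell^6\le C\Lambda^{-2}\beta^2$. Inside it, Lemma 4.1 with $\vartheta=1$ replaces $u_{\rm lin}$ by $u$ within the permitted error, because $W*\tilde w_\Lambda\le C\tilde w_\Lambda$. So the left side in the lemma is at least $c\|\chi h\|_*^2-C\Lambda^{-2}\beta^2$.

It remains to prove that $\Gamma(x)\le C\|\chi h\|_*^2+C\Lambda^{-2}\beta^2$. Let $\zeta$ be a standard cutoff, equal to $1$ on $B_{4\Lambda}$ and supported in $B_{5\Lambda}$. The function $\Lambda^{-n/2}\zeta/\chi$ is bounded and has Lipschitz constant $C/\Lambda$. By (2.2),
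$$\Lambda^{-n}\|\zeta h\|_*^2\le C\|\chi h\|_*^2+C\Lambda^{-2}\beta^2 .$$

At the point with coordinate $y$, apply (4.3) to the linear map with matrix $(\delta+h(y))^{1/2}$. This bounds the first term of $\Gamma$ by
$$Cr^4+C\Lambda^{-n}\int_{B_{2\Lambda}}\int|h(y+v)-h(y)|^2w(v)\,dv\,dy .$$
Here $r^4\le\Lambda^{-4}\beta^2$. The region $|v|\le\Lambda$ contributes at most $C\Lambda^{-n}\|\zeta h\|_*^2$, by (2.2). In the region $|v|>\Lambda$ we have $w(v)\le C\Lambda^{-8}w_\Lambda(y+v)$, so it contributes at most $C\Lambda^{-8}\beta^2$.

By Lemma 4.1, the second term of $\Gamma$ is at most
$$C\Lambda^{-n}\int_1^{\Lambda^2}\!\int_{B_{3\Lambda}}|\partial^2e^{t\Delta}h|^2+C_\Lambda\beta^4 .$$
Plancherel's theorem gives $\int_1^\infty\|\partial^2e^{t\Delta}(\zeta h)\|^2dt\le C\|\zeta h\|_*^2$. On $B_{3\Lambda}$, for $t\le\Lambda^2$, we have $|\partial^2e^{t\Delta}((1-\zeta)h)|\le C\Lambda^{-2}\beta$. Finally $\beta\le C\varepsilon$, so $C_\Lambda\beta^4\le\Lambda^{-2}\beta^2$ for small $\varepsilon$. ∎

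The second inequality controls $b$ by the Ricci curvature.

**Lemma 5.2.** *Let $K\ge2$, $\varepsilon\le\varepsilon(n,K)$ and $K\ell\le\varepsilon$. Put $B'=B(x,4K\ell)$. Then, with $C$ independent of $K$,*
$$b(x,\ell)^2\le C\int_{B'}b(\cdot,\ell/K)^2w_\ell(d(x,\cdot))\,d\mu_0+CK^{-4}b(x,K\ell)^2+C_K\ell^{2-n}\int_{\ell^2/K^2}^{K^2\ell^2}\!\int_{B'}|\operatorname{Ric}|^2d\mu_t\,dt .$$

*Proof.* Take a good chart $\Phi$ at $(x,K\ell)$, and put $\beta=b(x,K\ell)$. Divide all lengths by $\ell$, keeping the numbers $b$ unchanged. We have $\ell^4\le K^{-4}\beta^2$, and errors of size $C_K\varepsilon\beta^2$ are acceptable.

Define
$$T_sh=\int_0^sPe^{t\Delta}h\,dt=h-e^{s\Delta}h+\mathcal L_{Y_s}\delta,\qquad Y_s=\int_0^s\mathsf Be^{t\Delta}h\,dt .$$
Let $\mathsf p$ be the first-order Taylor polynomial of $e^{K^2\Delta}h$ at $0$. On $B_K$ we have $|e^{K^2\Delta}h-\mathsf p|\le CK^{-2}\beta|y|^2$. As $\mathsf p$ is affine, $\mathsf p=\mathcal L_{Y'}\delta$ for a quadratic vector field $Y'$ with $|\nabla Y'|\le C\beta(1+|y|/K)$. Put $X=Y'-Y_{K^2}$. Then
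$$h-\mathcal L_X\delta=T_{K^2}h+\big(e^{K^2\Delta}h-\mathsf p\big).$$

By (CZ), $\|\nabla X\|_{w_K}\le C\beta$ and $\int(|h|^4+|\nabla X|^4)w\le C_K\varepsilon\beta^2$. Also
$$s_{\delta+h}(\mathrm{id}+X)\le C\big(|h-\mathcal L_X\delta|+|h|^2+|\nabla X|^2\big).$$
Apply (4.3), using $w\le CK^{-8}w_K$ outside $B_K$ and $\int|y|^4w<\infty$. This gives
$$b(x,\ell)^2\le C\int_{B_K}|T_{K^2}h|^2w+CK^{-4}\beta^2 .$$
By Lemma 4.1, the part $T_{K^2}h-T_{K^{-2}}h$ contributes at most the Ricci term in the statement plus $C_K\beta^4$.

It now suffices to prove, for $y\in B_{2K}$ and $b'=b(\Phi^{-1}y,\ell/K)$, that
$$K^n\int_{B(y,1/K)}|T_{K^{-2}}h|^2\le Cb'^2+C_K\varepsilon\beta^2,\tag{5.1}$$
and to integrate this against $w(y)\,dy$.

Let $\Theta$ be the transition map to a good chart at $(\Phi^{-1}y,\ell/K)$ for the same extension $g^x$. Let $\delta+h'$ be the metric in that chart, so that $\delta+h=\Theta^*(\delta+h')$. Translate and rescale so that $B(y,1/K)$ becomes $B_1$. By (4.2),
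$$\int s_\delta(\Theta)^4w\le C\varepsilon\int\big(|h|^2+|h'\circ\Theta|^2\big)w\le C\varepsilon\,(b'^2+C_K\beta^2)=:\eta .$$
Apply (R) with $p=4$ on each $B_s$, $s\ge1$, and compare the resulting rotations on $B_1$. After composing $\Theta$ with one rotation, $X'=\Theta-\mathrm{id}$ satisfies $\int_{B_s}|\nabla X'|^4\le Cs^{n+N}\eta$ for all $s\ge1$. Since $2N>n+N$, we get $\int|\nabla X'|^4\tilde w_1\le C\eta$.

Now $|h-\mathcal L_{X'}\delta|\le|\nabla X'|^2+C|h'\circ\Theta|$. The operator $T_1$ annihilates $\mathcal L_{X'}\delta$, and it is bounded on $L^2(\tilde w_1)$ by (CZ). This proves (5.1). ∎

## 6. Summation over scales

Let $\rho>0$ solve the conjugate heat equation $-\partial_t\rho=\Delta\rho-R\rho$, normalized so that the $d\nu_t=\rho\,d\mu_t$ are probability measures. We use the standard identity
$$m(t):=\int R\,d\nu_t,\qquad m'(t)=2\int|\operatorname{Ric}|^2d\nu_t .$$

**Theorem 6.1.** *There are $\varepsilon,r_*,\gamma,c,C>0$, depending only on $n$, with the following property. Let the flow be $\varepsilon$-tame, and suppose that*
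$$\sqrt t\,|\nabla\log\rho|+t\,|\partial_t\log\rho|\le\varepsilon\qquad(0<t\le1).\tag{6.1}$$
*If $r\le r_*$, $|\kappa|\le r^{-2}$ and $S_r(g(0),\cdot)\ge\kappa$, then*
$$m(1)\ge\kappa+c\big(m(1)-m(r^2)\big)-Cr^\gamma .$$

*Proof.* We choose constants $\sigma,K,J,\varepsilon,r_*$ in this order.

**The weight.** Suppose $d(x,y)\le1$, and put $\tau=\max\{s,t,d(x,y)^2\}$. Join $(x,t)$ to $(y,s)$ by a path that moves in space only at time $\tau$. Then (6.1) and (4.1) give
$$\rho(x,t)\le e^{3\varepsilon}\Big(\frac{\tau^2}{st}\Big)^\varepsilon\rho(y,s).\tag{6.2}$$
In particular there is $C_0(n)\ge1$ with
$$\int_{B(y,1)}w_\ell(d(x,y))\,d\nu_{\ell^2}(x)\le C_0\,\rho(y,\ell^2).\tag{6.3}$$
Put $\sigma=1/(2C_0)$. In the remaining comparisons of $\rho$, the ratio $\tau^2/(st)$ is bounded in terms of $K$ and $J$. We take $\varepsilon$ so small that the factor in (6.2) is then at most $2$.

Let $\ell_j=K^jr$, and let $j_*$ be the last index with $\ell_{j_*}\le\varepsilon$. Choose $r_*$ so that $j_*>J$. Put
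$$E_j=\ell_j^{-2}\int b(\cdot,\ell_j)^2\rho(\cdot,\ell_j^2)\,d\mu_0,\qquad\mathcal E=E_0+m(1)-m(r^2).$$
By (4.1), (4.4) and (6.2), we have $E_j\asymp\ell_j^{-2}\int b(\cdot,\ell_j)^2d\nu_{\ell_j^2}$. In particular $E_{j_*}\le CK^2$.

**A scale with small loss.** Integrate Lemma 5.2 against $\ell_j^{-2}\rho(\cdot,\ell_j^2)\,d\mu_0$. For $0<j<j_*$ this gives
$$E_j\le CK^{-2}(E_{j-1}+E_{j+1})+C_K\mathcal R_j,\qquad\mathcal R_j=m(\ell_{j+1}^2)-m(\ell_{j-1}^2).$$
Fix $K\ge\Lambda_0(n,\sigma)$ with $CK^{-2}\le1/4$. The discrete maximum principle yields
$$E_j\le2^{-j}E_0+2^{j-j_*}E_{j_*}+C\sum_{0<i<j_*}2^{-|i-j|}\mathcal R_i .$$
Sum over $1\le j\le J$, and use $\sum_i\mathcal R_i\le2(m(1)-m(r^2))$. We find $j\in\{1,\dots,J\}$ with
$$E_j\le C\mathcal E/J+C\,2^{J-j_*},\tag{6.4}$$
where $C$ is independent of $J$.

**The gain.** Apply Lemma 5.1 with $\ell=\ell_j$, and put $I_\pm=\int u_\pm\,d\nu_{\ell^2}$. Since $\Gamma\ge0$, the lemma gives the pointwise bound
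$$u_-\le\sigma\int_{B(x,1)} u_+w_\ell\,d\mu_{\ell^2}+C\ell^{-2}b(x,\ell)^2.$$
Integrating this and the lemma itself, and using (6.3), we obtain
$$I_-\le\tfrac12I_++CE_j,\qquad\tfrac32I_+-I_-\ge c\int\Gamma\,d\nu_{\ell^2}-CE_j .$$
Hence $2(I_+-I_-)\ge c\int\Gamma\,d\nu_{\ell^2}-CE_j$. By Fubini's theorem, (4.1) and (6.2), it follows that
$$m(\ell^2)-\kappa\ge c\big(E_0+m(\ell^2)-m(r^2)\big)-CE_j,$$
with $c\le1$ and $C$ independent of $J$.

Add $m(1)-m(\ell^2)\ge0$ to both sides, and use (6.4):
$$m(1)-\kappa\ge(c-C/J)\,\mathcal E-C\,2^{J-j_*}.$$
Fix $J$ with $C/J\le c/2$. Finally, $2^{-j_*}\le Cr^\gamma$ with $\gamma=\log2/\log K$. ∎

Condition (6.1) holds automatically at small times.

**Lemma 6.2.** *On an $\varepsilon$-tame flow, suppose that $|\nabla\log\rho|\le p_1$ at $t=1$. Then the left side of (6.1) is at most $C\varepsilon$ for $t\le t_1:=\frac12\min\{1,(\varepsilon/p_1)^4\}$.*

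*Proof.* The function $\varphi=\log\rho$ solves $-\partial_t\varphi=\Delta\varphi+|\nabla\varphi|^2-R$. Let $p(t)=\max|\nabla\varphi|$. Bochner's formula and the maximum principle give
$$-p'\le\frac p{4t}+C\varepsilon t^{-3/2}.$$
So $p(t)\le p_1t^{-1/4}+C\varepsilon t^{-1/2}$, which is at most $C\varepsilon t^{-1/2}$ for $t\le2t_1$.

The form $d\varphi$ solves
$$-\partial_td\varphi=\Delta d\varphi-\operatorname{Ric}(d\varphi)+2\nabla_{\nabla\varphi}d\varphi-dR .$$
Regard this as a linear system on the time interval $[t,2t]$. In the tame charts, rescaled by $\sqrt t$, its coefficients are bounded and its leading coefficients are Lipschitz. The solution and the source are $O(\varepsilon)$. Interior estimates give $|\nabla^2\varphi|\le C\varepsilon/t$, and the equation for $\varphi$ then bounds $\partial_t\varphi$. ∎

## 7. Proofs of the main theorems

Fix $\varepsilon'=\varepsilon'(n)\le\varepsilon$ so small that Lemma 6.2, applied to an $\varepsilon'$-tame flow, gives (6.1) for $t\le t_1$ with the $\varepsilon$ of Theorem 6.1.

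### Proof of Theorem A

The implication (2)⇒(1) follows from the expansion of ball volumes for smooth metrics.

Assume (1). We may suppose that each $g_i$ is smooth. Indeed, replacing $g_i$ by a smooth metric between $g_i$ and $(1+r_i^3)g_i$ lowers $S_{r_i}$ by at most $O(r_i)$. Fix $\kappa'<\kappa$, so that $S_{r_i}(g_i,\cdot)\ge\kappa'$ for large $i$.

**Uniformly tame flows.** Let $\eta>0$ be small. Since $g$ is continuous, there are finitely many smooth metrics $\hat g_\alpha$ on $M$ with $|g-\hat g_\alpha|<\eta$, such that $\hat g_\alpha$ is flat on an open set $U_\alpha$ and the $U_\alpha$ cover $M$. For large $i$, let $\tilde g_{i,\alpha}(t)$ be the Ricci–DeTurck flow from $g_i$ with background $\hat g_\alpha$, given by (F2).

Let $g'$ be a smooth metric with $|g'-\hat g_\alpha|\le2\eta$, and put $v=\tilde g_{i,\alpha}-g'$. Since $|v|$ is small, the gradient terms in the evolution of $|v|^2$ are absorbed, and
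$$\partial_t|v|^2\le\tilde g_{i,\alpha}^{ab}\hat\nabla_a\hat\nabla_b|v|^2+C(g',\hat g_\alpha).$$
Therefore
$$\sup|\tilde g_{i,\alpha}(t)-g'|^2\le\sup|g_i-g'|^2+C(g',\hat g_\alpha)\,t.\tag{7.1}$$

Multiply all metrics by one large constant, and rescale $r_i,\kappa,\kappa'$ accordingly. Then the following hold:

* every point is the centre of a Euclidean ball of radius $11$ for some $\hat g_\alpha$;
* the flows exist on $[0,1]$ and, by (7.1), stay within $2\eta$ of $\hat g_\alpha$;
* $|\hat\nabla^5\tilde g_{i,\alpha}|\le C(n)t^{-5/2}$.

By uniqueness, the flows $\tilde g_{i,\alpha}$ for different $\alpha$ represent the same Ricci flow $g_i(t)$. By interpolation, this flow is $\varepsilon'$-tame if $\eta$ was chosen small enough.

**The curvature bound.** Fix $T\in(0,1]$ and $\iota>0$. The metrics $g_i(T)$ have geometry, volume and $|\nabla R|$ bounded uniformly in $i$. Let $\rho_i(\cdot,T)$ be the probability density proportional to $\exp(-aR_{g_i(T)})$. For $a$ large, independently of $i$,
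$$m_i(T)\le\min R_{g_i(T)}+\iota .$$
Also $|\nabla\log\rho_i|$ is bounded at time $T$, uniformly in $i$.

Solve the conjugate heat equation backwards from time $T$. By Lemma 6.2 and rescaling, (6.1) holds on an interval $(0,t_*]$, with $t_*\le T$ independent of $i$. Apply Theorem 6.1 to $t_*^{-1}g_i(t_*t)$. For large $i$ it gives
$$m_i(T)\ge m_i(t_*)\ge\kappa'-Ct_*^{-1}\big(r_i/\sqrt{t_*}\big)^\gamma .$$
Let $i\to\infty$, and then let $\iota\to0$ and $\kappa'\to\kappa$. We obtain $\liminf_i\min R_{g_i(T)}\ge\kappa$.

Fix one $\alpha$. By (F2), a subsequence of $\tilde g_{i,\alpha}(T)$ converges smoothly to a metric $g_T$, and $R_{g_T}\ge\kappa$. By (7.1),
$$\sup|g_T-g'|^2\le\sup|g-g'|^2+C(g',\hat g_\alpha)\,T .$$
Since $g'$ can be taken arbitrarily close to $g$, the metrics $g_T$ converge uniformly to $g$ as $T\to0$. ∎

### Proof of Theorem C

Suppose that every $r$-ball in the universal cover has volume at most $\omega_nr^n$. We show that $g$ is flat. Rescale so that $r=1$.

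By (F1), the Ricci flow $g(t)$ exists for all time. Let $T$ be large, and pass to a finite cover on which $g_0$ has injectivity radius at least $20\sqrt T$. If $\varepsilon_n$ is small, the flow $(2T)^{-1}g(2Tt)$ on this cover is $\varepsilon'$-tame. Also $S_1\ge0$ on the cover.

Take $\rho$ constant at time $2T$. By Lemma 6.2, condition (6.1) holds for $t\le T$. Apply Theorem 6.1 to $T^{-1}g(Tt)$, with radius $T^{-1/2}$ and $\kappa=0$. Since $|R(\cdot,T)|\le C/T$, scaling back gives
$$2\int_1^2\!\int|\operatorname{Ric}|^2d\nu_t\,dt\le m(T)-m(1)\le C/T .$$

The function $\rho$ is invariant under deck transformations. So this inequality descends to $T^n$, with $\rho$ renormalized to have mass one. For $1\le t\le2$ we have $|\nabla\log\rho|\le1$. Hence the renormalized density has a positive lower bound on $T^n\times[1,2]$ that does not depend on $T$.

Letting $T\to\infty$ shows that $g(1)$ is Ricci-flat. By backward uniqueness (F3), so is $g$. A Ricci-flat torus is flat by Bochner's theorem. ∎

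## References

[B] R. Bamler, *A Ricci flow proof of a result by Gromov on lower bounds for scalar curvature*, Math. Res. Lett. 23 (2016).

[BG] P. Burkhardt-Guim, *Pointwise lower scalar curvature bounds for $C^0$ metrics via regularizing Ricci flow*, Geom. Funct. Anal. 29 (2019); arXiv:1907.13116.

[BI] D. Burago, S. Ivanov, *On asymptotic volume of tori*, Geom. Funct. Anal. 5 (1995).

[CDM] S. Conti, G. Dolzmann, S. Müller, *Korn's second inequality and geometric rigidity with mixed growth conditions*, Calc. Var. PDE 50 (2014).

[CV] O. Chodosh, N. Vikman, *Macroscopic scalar curvature bounds on surfaces*, arXiv:2609.00186.

[CZh] B.-L. Chen, X.-P. Zhu, *Uniqueness of the Ricci flow on complete noncompact manifolds*, J. Differential Geom. 74 (2006).

[D] J. Deng, *Curvature-dimension condition meets Gromov's $n$-volumic scalar curvature*, SIGMA 17 (2021), 013.

[FJM] G. Friesecke, R. James, S. Müller, *A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity*, Comm. Pure Appl. Math. 55 (2002).

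[G1] M. Gromov, *Large Riemannian manifolds*, Lecture Notes in Math. 1201 (1986).

[G2] M. Gromov, *Dirac and Plateau billiards in domains with corners*, Cent. Eur. J. Math. 12 (2014).

[G3] M. Gromov, *101 questions and problems around scalar curvature*, preprint (2017).

[GL] M. Gromov, H. B. Lawson, *Spin and scalar curvature in the presence of a fundamental group I*, Ann. of Math. 111 (1980).

[Gu1] L. Guth, *Metaphors in systolic geometry*, Proc. ICM 2010; arXiv:1003.4247.

[Gu2] L. Guth, *Volumes of balls in large Riemannian manifolds*, Ann. of Math. 173 (2011).

[K] B. Kotschwar, *Backwards uniqueness for the Ricci flow*, Int. Math. Res. Not. (2010).

[KL] H. Koch, T. Lamm, *Geometric flows with rough initial data*, Asian J. Math. 16 (2012).

[LLS] M.-C. Lee, F. Litzinger, M. Simon, *Spaces with distributional scalar curvature bounded from below: optimal regularity and positive mass*, arXiv:2606.23272.

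[LP] M. Lewicka, M. R. Pakzad, *Scaling laws for non-Euclidean plates and the $W^{2,2}$ isometric immersions of Riemannian metrics*, ESAIM Control Optim. Calc. Var. 17 (2011).

[S] M. Simon, *Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature*, Comm. Anal. Geom. 10 (2002).

[SSS] O. Schnürer, F. Schulze, M. Simon, *Stability of Euclidean space under Ricci flow*, Comm. Anal. Geom. 16 (2008).

[SY] R. Schoen, S.-T. Yau, *On the structure of manifolds with positive scalar curvature*, Manuscripta Math. 28 (1979).

[WW] C. Wang, Z. Wang, *Distributional scalar curvature and small ball volumes*, arXiv:2611.39757.
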